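# Graph-codes: polynomial decay, uniformity of all orders, and a reduction to $K_4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Rancourt, Dodos and Tyros proved that extremal graph-codes are asymptotically Fourier uniform when every forbidden graph has an even number of edges. We show that if one forbidden graph is even-decomposable, then every code has polynomially small density, and so is uniform of every order at a polynomial rate. This answers Alon's question on graph-codes for almost all graphs with an even number of edges. For finite families the condition is also necessary for polynomial decay, and the construction showing this proves a conjecture of Versteegen. Finally, we show that Alon's question for all graphs is equivalent to its special case $K_4$.

## 1. Introduction

Let $G_n=\mathbb F_2^{\binom{[n]}2}$ be the space of simple graphs on $[n]$, with uniform probability measure $\mathbb P$. For a graph $F$ and an injection $\phi:V(F)\to[n]$, the image $\phi F\in G_n$ is a *copy* of $F$.

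Let $\mathcal H$ be a family of nonempty graphs without isolated vertices. A set $A\subseteq G_n$ is an *$\mathcal H$-code* if no sum of two of its elements is a copy of a member of $\mathcal H$. Let $\delta_n(\mathcal H)$ be the largest density of an $\mathcal H$-code, and call a code *extremal* if it attains this density. We write $\delta_n(H)$ when $\mathcal H=\{H\}$. A graph is *even* if it has an even number of edges.

### Previous results

Alon [1] asked whether $\delta_n(H)\to0$ for every even $H$. This is Problem 1.4 of [7], and the case $H=K_4$ is Problem 1.3 there. De Rancourt, Dodos and Tyros [7, Theorem 1.12] proved the following weaker conclusion, in terms of the Gowers norms $U_d$. If all members of $\mathcal H$ are even, then extremal $\mathcal H$-codes satisfy
$$\|1_A-\mathbb P[A]\|_{U_2}=o(1).\tag{1}$$
Their rate depends on the unknown rate of convergence of $\delta_n(\mathcal H)$.

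**Arbitrary codes.** Alon's question had been answered only for special graphs. Alon [1] treated stars, matchings, and graphs formed by gluing two copies of a graph along an independent set. Conlon, Lee and Versteegen [6] proved $\delta_n(H)=O(1/n)$ for positive graphs, which conjecturally are exactly these glued graphs. Bshouty [3] found the order of magnitude for complete bipartite graphs.

**Linear codes.** More was known for codes that are subspaces. Following Versteegen [12], call $F$ *even-decomposable* if $V(F)$ has an ordered partition into independent sets $I_1,\dots,I_s$ such that each $I_j$ sends an even number of edges to $I_1\cup\dots\cup I_{j-1}$.

Versteegen proved that linear $H$-codes have density $O(1/\log n)$ if $H$ is even, and density $n^{-\Omega(1)}$ if $H$ is even-decomposable. Janzer and Yip [9] proved that all but an $e^{-\Omega(h^2)}$ proportion of the even graphs on $h$ labelled vertices are even-decomposable. So is every $K_4$-free even graph [9].

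**Constructions.** An edge-coloured graph is *even-chromatic* if every colour appears an even number of times. Let $r_H(n)$ be the least number of colours in an edge-colouring of $K_n$ with no even-chromatic copy of $H$. Colourings with few colours give dense linear codes. Versteegen conjectured that $r_H(n)=n^{\Omega(1)}$ if and only if $H$ is even-decomposable, and proved the "if" direction [12] (see also [9]).

The converse was known for cliques. It was proved for $K_4$ [4], for $K_5$ [2, 8], for $K_8$ [13], and for $K_9$ and $K_{12}$ [10]. Very recently Zhang [14] proved $r_{K_t}(n)\le\exp(O_t((\log n)^{1-1/t}))$ for all $t\ge4$.

### New results

**Theorem 1.**

(a) *If $H$ is even-decomposable and has $h$ vertices, then for all $n\ge h$,*
$$\delta_n(H)\le 3\,(n-h+2)^{-2^{3-h}}.$$

(b) *For all $h,n\ge2$, there is a subspace of $G_n$ of density at least*
$$\exp\big(-O_h((\log n)^{1-1/h!})\big)$$
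*that is an $H$-code for every $H$ on at most $h$ vertices that is not even-decomposable.*

Thus $\delta_n(H)$ decays polynomially if and only if $H$ is even-decomposable. Part (a) applies to arbitrary codes. By [9], it answers Alon's question for every $K_4$-free even graph, and for all but an $e^{-\Omega(h^2)}$ proportion of the even graphs on $h$ vertices. It also gives the following strengthening of (1).

**Corollary 2.** *Suppose that $\mathcal H$ contains an even-decomposable graph on $h\le n$ vertices. Then every $\mathcal H$-code $A\subseteq G_n$, extremal or not, satisfies*
$$\|1_A-\mathbb P[A]\|_{U_d}\le 2\,(n-h+2)^{-2^{3-h-d}}\qquad\text{for all }d\ge2.$$
*If $\mathcal H$ is finite and nonempty and has no even-decomposable member, then there are $\mathcal H$-codes for which all these norms are at least $n^{-o(1)}$.*

All remaining cases of Alon's question reduce to a single graph.

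**Theorem 3.** *Let $H$ be an even graph on $h$ vertices, and put $\gamma=2^{-h-1}$. For all large $n$,*
$$\delta_n(H)\le\delta_{\lfloor n^\gamma\rfloor}(K_4)+n^{-\gamma}.$$
*In particular, Problems 1.3 and 1.4 of [7] are equivalent.*

Theorem 1(b) comes from the first part of the next result.

**Theorem 4.**

(a) *For each $h\ge2$, there is an edge-colouring of $K_n$ with $\exp(O_h((\log n)^{1-1/h!}))$ colours in which every even-chromatic subgraph on at most $h$ vertices is even-decomposable. Hence Versteegen's conjecture is true.*

(b) *For each $t\ge4$, there is an edge-colouring of $K_n$ with $\exp(O_t((\log n)^{1-1/(t-2)}\log\log n))$ colours in which every $K_t$ has a colour appearing exactly once.*

Part (b) improves Zhang's bound for general $t$. The special bounds known for $t\in\{4,5,8,9,12\}$ remain better.

We do not decide whether $\delta_n(K_4)\to0$. Nor do we prove higher-order uniformity for families with no even-decomposable member. For those families we record a more modest extension of (1), which is equivalent to the case $\dim\Xi=1$ below.

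**Proposition 5.** *Suppose that all members of $\mathcal H$ are even. Then*
$$\sum_{\xi\in\Xi\setminus\{0\}}|\widehat{1_A}(\xi)|^2=o(1),$$
*uniformly over extremal $\mathcal H$-codes $A\subseteq G_n$ and subspaces $\Xi\le G_n$ of dimension at most $\frac12\log_2\log_2n$.*

## 2. Three descriptions of even-decomposable graphs

Auxiliary graphs in the proofs may have isolated vertices.

Let $a,b$ be distinct nonadjacent vertices of $F$. To *merge* them is to replace them by one new vertex with neighbourhood $N(a)\triangle N(b)$. Call the result $F/ab$. Merging preserves the parity of the number of edges.

- $F$ is *collapsible* if a sequence of merges reduces it to one vertex.
- $F$ is *splittable* if it has one vertex, or if it is even and $V(F)$ can be partitioned into two nonempty sets that both induce splittable graphs.

The upper bound uses the first notion, and the construction uses the second.

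**Lemma 6.** *A graph with at least one vertex is even-decomposable if and only if it is splittable, and if and only if it is collapsible.*

*Proof.* We prove three implications, each by induction on the number of vertices.

*Even-decomposable implies splittable.* Edgeless graphs are splittable. If $F$ has a decomposition into nonempty blocks $I_1,\dots,I_s$ with $s\ge2$, then $F$ is even, $F[I_s]$ is edgeless, and $F-I_s$ is splittable by induction.

*Splittable implies collapsible.* Let $V_0,V_1$ be the two parts. Perform in $F$ a sequence of merges that collapses $F[V_0]$. These merges are legal in $F$ and do not change $F[V_1]$. Then collapse $F[V_1]$ in the same way. The remaining graph has two vertices and is even, so its vertices are nonadjacent and can be merged.

*Collapsible implies even-decomposable.* It suffices to show that if $F/ab$ is even-decomposable, then so is $F$.

Take a decomposition of $F/ab$. Call a vertex odd or even according to the parity of its number of neighbours in earlier blocks. Each block is independent and has an even number of odd vertices. So, as noted in [9], we may refine the decomposition until each block is either one even vertex or two odd vertices.

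Let $z$ be the merged vertex, $I$ its block, and $P$ the union of the earlier blocks. Replace $z$ by $a$ and $b$. This preserves the parity of the number of edges between any two blocks. All blocks remain independent, unless $I=\{z,w\}$ and $w$ is adjacent in $F$ to both $a$ and $b$.

In that case $w$ has an odd number of neighbours in $P$, and so does exactly one of $a,b$, say $a$. Replace the block $\{a,b,w\}$ by the three blocks $\{b\},\{w\},\{a\}$, in this order. The vertex $b$ has an even number of earlier neighbours. Each of $w$ and $a$ has exactly one earlier neighbour outside $P$, and hence an even number in total. This is an even decomposition of $F$. ∎

## 3. Upper bounds for arbitrary codes

Fix $A\subseteq G_n$. For a graph $F$ with at most $n$ vertices, put
$$p(F)=\Pr[\,x\in A\text{ and }x+\phi F\in A\,],$$
where $x\in G_n$ and the injection $\phi:V(F)\to[n]$ are uniform and independent. If $F$ is edgeless, then $p(F)=\mathbb P[A]$. If $A$ is an $H$-code, then $p(H)=0$.

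**Lemma 7.** *If $F$ has $k\le n$ vertices and $a,b$ are distinct nonadjacent vertices of $F$, then*
$$p(F/ab)\le\sqrt{p(F)}+\frac1{n-k+2}.$$

*Proof.* Put $W=V(F)\setminus\{a,b\}$, $m=n-k+2$ and $p'=p(F/ab)$. Choose independently a uniform $y\in G_n$ and a uniform injection $\psi:W\to[n]$. Let $R=\psi(F[W])$.

Since $a$ and $b$ are nonadjacent, $N(a)$ and $N(b)$ lie in $W$. For each of the $m$ vertices $u\notin\psi(W)$, let $S_u$ be the star joining $u$ to $\psi(N(a))$, and let $T_u$ be the star joining $u$ to $\psi(N(b))$. Define
$$B=\{u\notin\psi(W):\ y+S_u\in A\ \text{ and }\ y+R+T_u\in A\}.$$

For fixed $\psi$ and $u$, the graph $y+S_u$ is uniform in $G_n$. Its sum with $y+R+T_u$ is $R+S_u+T_u$, which is the copy of $F/ab$ with the merged vertex at $u$. Hence $\mathbb E|B|=mp'$.

If $u,v\in B$ are distinct, then $y+S_u\in A$ and $y+R+T_v\in A$. The sum of these two graphs is $R+S_u+T_v$, which is the copy of $F$ with $a$ at $u$ and $b$ at $v$. Hence
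$$\mathbb E\big[|B|(|B|-1)\big]\le m(m-1)\,p(F).$$

By Cauchy–Schwarz,
$$m^2p'^2\le\mathbb E|B|^2\le mp'+m^2p(F).$$
Thus $p'(p'-1/m)\le p(F)$, which gives the claim. ∎

Now let $A$ be an $H$-code, where $H$ has $h\le n$ vertices, and put $\varepsilon=1/(n-h+2)$. If $F$ is obtained from $H$ by $j\ge 0$ merges, then
$$p(F)\le3\,\varepsilon^{2^{1-j}}.\tag{2}$$
Indeed, $p(H)=0$, and the inductive step follows from Lemma 7 because $\sqrt3\,\varepsilon^{2^{-j}}+\varepsilon\le3\,\varepsilon^{2^{-j}}$.

**Proof of Theorem 1(a).** By Lemma 6, some $h-2$ merges turn $H$ into the edgeless graph on two vertices. Then (2) gives $\mathbb P[A]\le3\varepsilon^{2^{3-h}}$. ∎

**Proof of Theorem 3.** Let $A$ be an $H$-code. Starting from $H$, merge nonadjacent vertices until a complete graph $K_q$ remains, where $1\le q\le h$. At most $h-1$ merges are used, so (2) gives
$$p(K_q)\le 3\varepsilon^{2^{2-h}}=O_h(n^{-8\gamma}).$$
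If $q=1$, then $p(K_q)=\mathbb P[A]$ and we are done. Otherwise, since $K_q$ is even, we have $q=4k+s$ with $k\ge1$ and $s\in\{0,1\}$.

Put $m=\lfloor n^\gamma\rfloor$. Choose uniformly at random disjoint sets $B_0,B_1,\dots,B_m\subseteq[n]$ with $|B_0|=s$ and $|B_i|=k$ for $i\ge1$. Let $\Phi:G_m\to G_n$ be the linear map sending the edge $ij$ to the clique on $B_0\cup B_i\cup B_j$.

Let $K_Q$ be the clique on a four-element set $Q\subseteq[m]$. In the sum defining $\Phi(K_Q)$, an edge between $B_i$ and $B_j$, for distinct $i,j\in Q$, occurs once. An edge inside $B_0\cup B_i$, for $i\in Q$, occurs three times. There are no edges inside $B_0$. So $\Phi(K_Q)$ is the clique on $B_0\cup\bigcup_{i\in Q}B_i$, which is a uniformly random copy of $K_q$.

Choose an independent uniform $x\in G_n$, and set
$$A'=\{y\in G_m:\ x+\Phi y\in A,\ \text{ and }\ x+\Phi(y+K_Q)\notin A\text{ for all }Q\}.$$
This set is always a $K_4$-code. By the union bound, each $y$ belongs to $A'$ with probability at least $\mathbb P[A]-\binom m4p(K_q)$. Therefore
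$$\mathbb P[A]\le\delta_m(K_4)+O_h(n^{-4\gamma}).\qquad∎$$

## 4. The colourings

The vertices will be words. We label their prefixes so that two words rarely carry the same label after they diverge, in the spirit of Schulman's tree codes [11]. We then use the pigeonhole principle over several scales, an idea related to the colouring of Conlon, Fox, Lee and Sudakov [5].

### 4.1. Labelling prefixes

Let $\Sigma=\{0,1\}^\beta$, $V=\Sigma^D$ and $L=\beta D$, so that $|V|=2^L$. For $u\in V$ and $i\in[D]$, write $u_{<i}=(u_1,\dots,u_{i-1})$. For distinct $u,v\in V$, let $f(u,v)$ be the first position at which they differ.

Suppose that every word $w$ over $\Sigma$ of length less than $D$ has a label $\lambda(w)\in\{0,1\}^L$. Let $\lambda_\ell(w)$ be the first $\ell$ bits of this label, and put
$$Z_\ell(u,v)=\{i:\ f(u,v)\le i\le D,\ \ \lambda_\ell(u_{<i})=\lambda_\ell(v_{<i})\}.$$

**Lemma 8.** *The labels can be chosen so that $|Z_\ell(u,v)|\le5L/\ell$ for all distinct $u,v\in V$ and all $1\le\ell\le L$.*

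*Proof.* Choose the labels independently and uniformly. Fix $u\ne v$, a length $\ell$, and a set $I\subseteq\{f(u,v)+1,\dots,D\}$ with $\ell|I|>4L$. The $2|I|$ prefixes $u_{<i},v_{<i}$ with $i\in I$ are all distinct. So $I\subseteq Z_\ell(u,v)$ has probability $2^{-\ell|I|}<2^{-4L}$.

There are at most $2^{2L}\cdot L\cdot2^D\le2^{4L}$ choices of $(u,v,\ell,I)$. Hence some labelling avoids all these events. For that labelling, $|Z_\ell(u,v)|\le1+4L/\ell\le5L/\ell$. ∎

### 4.2. Splitting colourings

Let $c$ be a colouring of the ordered pairs of distinct elements of a set $V$. Call $c$ *$t$-splitting* if, for every $S\subseteq V$ with $2\le|S|\le t$, there are a nonconstant function $\sigma:S\to\{0,1\}$ and a function $\tau$ on colours such that
$$\sigma(u)=\tau(c(u,v))\qquad\text{for all distinct }u,v\in S.$$
Both $\sigma$ and $\tau$ may depend on $S$. The property is preserved by restriction to subsets of $V$.

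Put $g_2=1$ and $g_t=(t-1)g_{t-1}+1$. By induction, $g_t\le t!$.

**Lemma 9.** *For all $t\ge2$ and $L\ge1$, a set of size $2^L$ has a $t$-splitting colouring whose colours can be encoded with $O_t(L^{1-1/g_t})$ bits.*

*Proof.* For $t=2$, order the set and record whether $u<v$. Now let $t\ge3$, assume the lemma for $t-1$, and write $g=g_{t-1}$.

*Parameters.* By increasing $L$ by a factor $O_t(1)$, we may assume that $L=K^{g_t}$ for an integer $K\ge2$. Put
$$D=K^{t-1},\qquad\beta=K^{(t-1)(g-1)+1},\qquad\ell_j=\beta K^j\quad(0\le j\le t-1).$$
Then $\beta D=L=\ell_{t-1}$, and
$$\ell_{t-2}^{\,1-1/g}=K^{(t-1)(g-1)}=\beta/K\ge1.$$
So for each $0\le j\le t-2$, the induction hypothesis gives a $(t-1)$-splitting colouring $c_j$ of $\{0,1\}^{\ell_j}$ that uses $O_t(\beta/K)$ bits. Extend $c_j$ to pairs of equal elements by one extra colour.

*The colouring.* Take $V=\Sigma^D$, with the labels of Lemma 8. For each $0\le j\le t-2$, the colour $c(u,v)$ records:

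1. the set $Z_{\ell_{j+1}}(u,v)$;
2. the letter $u_i$ and the label $\lambda_{\ell_j}(u_{<i})$, for each $i\in Z_{\ell_{j+1}}(u,v)$;
3. the colour $c_j\big(\lambda_{\ell_j}(u_{<i}),\lambda_{\ell_j}(v_{<i})\big)$, for each $i\in[D]$.

For each $j$, item 1 takes $D\le L/K$ bits. Item 2 takes at most $(5L/\ell_{j+1})\cdot2\ell_j=10L/K$ bits. Item 3 takes $O_t(D\beta/K)=O_t(L/K)$ bits. The total is $O_t(L/K)=O_t(L^{1-1/g_t})$.

*Verification.* Let $2\le|S|\le t$, and let $i$ be the **largest** value of $f(u,v)$ over distinct $u,v\in S$. Two elements of $S$ agree before position $i$ and differ at position $i$. So $u\mapsto u_{<i}$ takes at most $t-1$ values on $S$, and $u\mapsto u_i$ is not constant on $S$.

For $0\le j\le t-1$, define $\mu_j(u)=\lambda_{\ell_j}(u_{<i})$. These $t$ maps induce successively finer partitions of $S$, each with between $1$ and $t-1$ classes. Hence, for some $j\le t-2$, the maps $\mu_j$ and $\mu_{j+1}$ induce the same partition. Since $i\ge f(u,v)$ for all distinct $u,v\in S$, it follows that
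$$i\in Z_{\ell_{j+1}}(u,v)\iff\mu_j(u)=\mu_j(v).\tag{3}$$
Note that $i$ and $j$ depend only on $S$.

Suppose first that $\mu_j$ is constant on $S$. By (3) and item 2, $c(u,v)$ records $u_i$ for all distinct $u,v\in S$. We may take $\sigma(u)$ to be any $\{0,1\}$-valued function of $u_i$ that is nonconstant on $S$.

Otherwise $2\le|\mu_j(S)|\le t-1$. Let $\sigma',\tau'$ witness the splitting property of $c_j$ on $\mu_j(S)$, and put $\sigma=\sigma'\circ\mu_j$. This function is nonconstant. To recover $\sigma(u)$ from $c(u,v)$, first use item 1 to check whether $i\in Z_{\ell_{j+1}}(u,v)$.

- If so, item 2 gives $\mu_j(u)$, and hence $\sigma(u)$.
- If not, then $\mu_j(u)\ne\mu_j(v)$ by (3). Item 3 gives $c_j(\mu_j(u),\mu_j(v))$, and applying $\tau'$ gives $\sigma(u)$. ∎

**Proof of Theorem 4(a).** Lemma 9, with $t=h$ and $L=\lceil\log_2n\rceil$, gives an $h$-splitting colouring $c$ of $[n]$. Colour the edge $uv$, where $u<v$, by
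$$\chi(uv)=(c(u,v),c(v,u)).$$
The number of colours is as stated.

Let $F$ be an even-chromatic graph on a vertex set $S$ with $1\le |S|\le h$. We show by induction on $|S|$ that $F$ is splittable, which suffices by Lemma 6. The case $|S|=1$ is trivial.

If $|S|\ge2$, take the function $\sigma$ associated with $S$. For $u,v\in S$, the colour $\chi(uv)$ determines the integer $\sigma(u)+\sigma(v)$. So the edges inside $\sigma^{-1}(0)$, the edges inside $\sigma^{-1}(1)$, and the edges between these sets use three disjoint sets of colours. Therefore $F[\sigma^{-1}(0)]$ and $F[\sigma^{-1}(1)]$ are even-chromatic, and they are splittable by induction. Since $F$ is even, it is splittable. ∎

**Proof of Theorem 1(b).** We use the standard passage from colourings to codes [1, 12]. Let $\chi$ be the colouring of Theorem 4(a), with colour set $[r]$. Put $e=\binom h2$, and let $s$ be least with $2^s>(r+1)^e$.

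Choose $w_1,\dots,w_r\in\mathbb F_2^s$ greedily, so that none is a sum of fewer than $e$ earlier vectors (including the empty sum). Then every nonempty set of at most $e$ of these vectors has nonzero sum.

Let $A$ be the kernel of the linear map $x\mapsto\sum_{uv\in x}w_{\chi(uv)}$. Its density is at least $2^{-s}\ge\frac12(r+1)^{-e}$. Every member of $A$ with at most $e$ edges is even-chromatic. So $A+A=A$ contains no copy of a graph on at most $h$ vertices that is not even-decomposable. ∎

### 4.3. A better bound for cliques

**Proof of Theorem 4(b).** By rounding up and restricting, we may assume that $n=2^L$ with $L=K^{t-2}$ for an integer $K\ge2$. Apply Lemma 8 with $\beta=1$. Put $\ell_0=0$ and $\ell_j=K^j$ for $1\le j\le t-3$.

The colour of the edge $uv$ records:

- the position $f(u,v)$ and the label $\lambda_{\ell_{t-3}}(u_{<f(u,v)})$;
- all tuples $\big(j,\,i,\,\lambda_{\ell_{j-1}}(u_{<i}),\,u_i+v_i\big)$ with $1\le j\le t-3$ and $i\in Z_{\ell_j}(u,v)$, where the sum is taken in $\mathbb Z$.

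This information is symmetric in $u$ and $v$. By Lemma 8, it takes $O_t((L/K)\log L)$ bits, as required.

We show by induction on $|S|$ that every set $S$ with $2\le|S|\le t$ spans an edge whose colour appears only once in $S$. Choose $u,v\in S$ maximizing $i=f(u,v)$. If the colour of $uv$ is unique, we are done. Otherwise another edge $u'v'$ in $S$ has the same colour. These two edges are disjoint: if, say, $u=u'$, then $f(v,v')>i$, because the alphabet is binary.

Put
$$T_j=\{w\in S:\lambda_{\ell_j}(w_{<i})=\lambda_{\ell_j}(u_{<i})\}.$$
Then $S=T_0\supseteq\dots\supseteq T_{t-3}\supseteq\{u,v,u',v'\}$. These $t-2$ sets have sizes between $4$ and $t$, so $T_{j-1}=T_j$ for some $j$.

Let $T=\{w\in T_j:w_i=0\}$. It contains exactly one endpoint of each of $uv$ and $u'v'$, so $2\le|T|<|S|$. An edge of $S$ records the tuple $(j,i,\lambda_{\ell_{j-1}}(u_{<i}),0)$ if and only if both its endpoints lie in $T$. So the colours used inside $T$ appear nowhere else in $S$. Applying the induction hypothesis to $T$ finishes the proof. ∎

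## 5. Uniformity

**Proof of Corollary 2.** Put $f=1_A-\mathbb P[A]$. By Hölder's inequality and $|f|\le1$,
$$\|f\|_{U_d}^{2^d}\le\mathbb E|f|^{2^d}\le\mathbb Ef^2\le\mathbb P[A].$$
The first claim now follows from Theorem 1(a).

For the second claim, take the subspace $A$ from Theorem 1(b). For large $n$ it is proper, so some nontrivial character equals $1$ on $A$. The corresponding Fourier coefficient of $f$ is $\mathbb P[A]$. Hence
$$\|f\|_{U_d}\ge\|f\|_{U_2}=\|\widehat f\|_{\ell_4}\ge\mathbb P[A]\ge n^{-o(1)}.\qquad∎$$

**Proof of Proposition 5.** This is a multicolour version of the argument of [7, Lemma 3.4]. Let $W=\Xi^\perp$, and colour each edge by its class in $G_n/W$. There are at most $\sqrt{\log_2n}$ colours. The $q$-colour Ramsey number of $K_m$ is at most $q^{qm}$ for $q\ge2$. So for large $n$ there is a monochromatic clique $S$ of size $m=\lfloor(\log_2n)^{1/4}\rfloor$. The space $E$ of even graphs on $S$ then lies in $W$.

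Fix an edge $e$ inside $S$. For any $x\in G_n$, the set $C=\{y\in E:x+y\in A\}$ is an $\mathcal H$-code. So is the disjoint union $C\cup(C+e)$, because all members of $\mathcal H$ are even. Hence $|C|/|E|\le\delta_m(\mathcal H)$.

Let $g(x)$ be the density of $A$ in $x+W$. Since $x+W$ is a union of cosets of $E$, we have $0\le g\le\delta_m(\mathcal H)$. Also $\mathbb Eg=\delta_n(\mathcal H)$. By Parseval's identity,
$$\sum_{\xi\in\Xi\setminus\{0\}}|\widehat{1_A}(\xi)|^2=\mathbb Eg^2-(\mathbb Eg)^2\le\delta_n(\mathcal H)\big(\delta_m(\mathcal H)-\delta_n(\mathcal H)\big).$$
The sequence $\delta_n(\mathcal H)$ is non-increasing [7, Fact 1.11], and $m\to\infty$. So the right-hand side tends to zero. ∎

## References

1. N. Alon, *Graph-codes*, European J. Combin. 116 (2024), 103880.
2. P. Bennett, E. Heath and S. Zerbib, *Edge-coloring a graph $G$ so that every copy of a graph $H$ has an odd color class*, preprint, 2023.
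3. N. H. Bshouty, *Sharp bounds for graph-codes avoiding complete bipartite differences*, arXiv:2610.35136.
4. A. Cameron and E. Heath, *New upper bounds for the Erdős–Gyárfás problem on generalized Ramsey numbers*, Combin. Probab. Comput. 32 (2023).
5. D. Conlon, J. Fox, C. Lee and B. Sudakov, *The Erdős–Gyárfás problem on generalized Ramsey numbers*, Proc. London Math. Soc. 110 (2015).
6. D. Conlon, J. Lee and L. Versteegen, *Around the positive graph conjecture*, arXiv:2404.17467.
7. N. de Rancourt, P. Dodos and K. Tyros, *Uniformity of extremal graph-codes*, arXiv:2602.03298.
8. G. Ge, Z. Xu and Y. Zhang, *A new variant of the Erdős–Gyárfás problem on $K_5$*, arXiv:2306.14682.
9. O. Janzer and F. Yip, *The probability that a random graph is even-decomposable*, arXiv:2409.11152.
10. L. Li, G. Yan and Z. Ye, *A variant of the Erdős–Gyárfás problem for $K_9$ and $K_{12}$*, arXiv:2611.30718.
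11. L. J. Schulman, *Coding for interactive communication*, IEEE Trans. Inform. Theory 42 (1996).
12. L. Versteegen, *Upper bounds for linear graph codes*, Random Structures Algorithms (2025).
13. F. Yip, *A variant of the Erdős–Gyárfás problem for $K_8$*, preprint, 2024.
14. Y. Zhang, *A subpolynomial bound for the odd-Ramsey numbers of cliques*, arXiv:2612.11800.
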